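# Character varieties and Langlands duality

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** In [L15], [L21] Lusztig partitions each connected component of a reductive group $G$ into Strata. For connected $G$ the indexing set is built from the 2-parabolic subgroups $W_{s,\kappa}$ of the Weyl group ([L15, 1.1], [L21, 5.4]). Here $s$ lies in a maximal torus, $\kappa$ lies in the dual torus, and $W_{s,\kappa}$ is generated by the reflections whose root kills $s$ and whose coroot kills $\kappa$. Since $s,\kappa$ enter symmetrically, the Strata of $G$ correspond to those of its Langlands dual $G^*$.

We show that the pairs $(s,\kappa)$ also govern the equation
$$h_1\cdots h_k[A_1,A'_1]\cdots[A_g,A'_g]=1$$
with the $h_j$ in prescribed conjugacy classes, and that their symmetry then becomes topological mirror symmetry. Our main result (Theorem 1.7) is the following.

(a) *For generic local monodromy, the character stacks of $G$ and of $G^*$ on a punctured surface have the same stringy $E$-polynomial.*

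The identity component of $G$ is any semisimple group and the genus is arbitrary. The monodromies may lie in non-identity components, and the punctures may carry Stokes data. In 5.1 we refine (a) to an endoscopic decomposition, which has content even when $G\cong G^*$. In 5.2 we give a version over any finite field with no genericity assumption.

An identity of this kind was conjectured by Hausel and Thaddeus [HT03] for Higgs bundles, and by Hausel [H05] for character varieties. For Higgs bundles and $SL_n,PGL_n$ it is proved in [GWZ20a]; see also [MS21] and, in the parabolic case, [Sh24]. For other groups there are results on anisotropic Hitchin fibres [N10], [GWZ20b]. These do not give (a), since the nonabelian Hodge correspondence does not preserve weights. For character varieties, the earlier work on this identity known to us concerns type $A$ ([H05], [Me15]). The ordinary $E$-polynomial in the tame case, for connected $G$ with connected centre, is computed in [KNWG].

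Our tool is a Hecke algebra with one idempotent for each pair $(s,\kappa)$. Its part $s=1$ is Yokonuma's algebra [Y67], which was applied to wild character varieties of $GL_n$ in [HMW19]; see also [KW26] for point counts on braid varieties. Obtaining $E$-polynomials by counting points is the method of [HR08]. The walks in 2.3 are Deodhar's [D85]; they were used to stratify character varieties of $GL_n$ in [M19].

Our results have two limitations. We need at least one puncture, and we compare $E$-polynomials, not individual cohomology groups.

**0.2.** *Notation.* For a complex variety $X$, $E(X)$ is the Hodge–Deligne polynomial of $H^*_c(X)$. Those which occur below depend only on the product of the two variables, which we denote by $q$. The same letter denotes the cardinal of a finite field $F_q$. We set $z=q^{1/2}-q^{-1/2}$ and $[A,A']=AA'A^{-1}A'^{-1}$.

## Contents

1. Definition of the stringy polynomial.
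2. A doubled Hecke algebra.
3. Examples.
4. Proof of Theorem 1.7.
5. Further results.

## 1. Definition of the stringy polynomial

**1.1.** Let $G^0$ be a split connected semisimple group over $\mathbf Z$, of rank $r$, with a pinning. We write $B=TU$ for its Borel subgroup, $W$ for its Weyl group, $\alpha_i$ for the simple roots and $\sigma_i$ for the simple reflections. Let $\Gamma$ be a finite group acting on $G^0$ by pinned automorphisms. We set
$$G=G^0\rtimes\Gamma,\qquad \hat W=W\rtimes\Gamma,\qquad N=N_G(T).$$
The length $w\mapsto|w|$ is extended to $\hat W$ and $N$, with $\Gamma$ in length $0$. Let $\dot w\in N(\mathbf Z)$ be the Tits representative of $w\in\hat W$, with $\dot c=c$ for $c\in\Gamma$. For a point $x$ of $G$ let $\nu(x)$ be the unique element of $N$ such that $x\in U\nu(x)U$.

Let $G^*=G^{*0}\rtimes\Gamma$, where $G^{*0}$ is the pinned group with the dual root datum. Its maximal torus is $T^*$, its roots are the coroots $\check\alpha$, and it has the same $\hat W$.

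**1.2.** A *puncture* consists of a sequence $i_1,\dots,i_m$ (with $m\ge0$), an element $c\in\Gamma$, and a factorization
$$T\xrightarrow{\ a\ }T'\xrightarrow{\ b\ }T$$
of the map $t\mapsto t\,w(t)^{-1}$, where $w=\sigma_{i_1}\cdots\sigma_{i_m}c$. Here $T'$ is a split torus, $a$ is surjective and $b$ has finite kernel. Thus $S=\ker a$ lies between the fixed point group $T^w$ and its identity component. The puncture is *tame* if $m=0$.

The *dual puncture* has the same $i_1,\dots,i_m,c$. Its two maps are the transpose $b^*:T^*\to T'^*$ and $\tau\mapsto w(a^*(\tau))^{-1}$. We set $S^*=\ker b^*$. Dualizing twice gives back $S$. If $w=1$, then $T'=1$, $S=T$ and $S^*=T^*$.

For $s\in T$ let $m(s)$ be the number of $l\in[1,m]$ such that the root $\beta_l=\sigma_{i_1}\cdots\sigma_{i_{l-1}}(\alpha_{i_l})$ kills $s$.

**1.3.** Fix a puncture and $t\in T$. Consider the tuples
$$(h,x_0U,\dots,x_mU,\tau)\in G^0c\times(G^0/U)^{m+1}\times T'$$
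such that $x_{l-1}^{-1}x_l\in B\dot\sigma_{i_l}B$ for all $l$, $x_m^{-1}hx_0\in Bc$, and
$$\nu(x_0^{-1}x_1)\cdots\nu(x_{m-1}^{-1}x_m)\,\nu(x_m^{-1}hx_0)=b(\tau)\,t\,\dot\sigma_{i_1}\cdots\dot\sigma_{i_m}c .$$
The group $T^{m+1}$ acts freely on them by $x_l\mapsto x_lt_l$, $\tau\mapsto a(t_0)^{-1}\tau$. Let $Y(t)$ be the quotient. It is a smooth $G^0$-variety of dimension $\dim G^0+m-\dim S$.

Thus a point of $Y(t)$ consists of a monodromy $h$, a gallery of Borel subgroups $B_l=x_lBx_l^{-1}$ from $B_0$ to $hB_0h^{-1}$ whose formal monodromy is prescribed by $t$, and a finite choice. The finite choice is absent when $S=T^w$.

**1.4.** We fix $g\ge0$ and $k\ge1$ punctures, whose data carry an index $j\in[1,k]$. We also fix $c'_i,c''_i\in\Gamma$ for $i\in[1,g]$ such that $c_1\cdots c_k\prod_i[c'_i,c''_i]=1$. For $\mathbf t=(t_j)\in T^k$ let
$$X\subset\prod_jY_j(t_j)\times\prod_i(G^0c'_i\times G^0c''_i)$$
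be defined by $h_1\cdots h_k\prod_i[A_i,A'_i]=1$. The *character stack* is $\mathcal M=[X/G^0]$. The dual punctures and an element $\mathbf t^*\in T^{*k}$ define in the same way a stack $\mathcal M^*$ for $G^*$.

We say that $\mathbf t$ is *generic* if the following holds.

(a) *Let $x_1,\dots,x_k\in W$. Let $W'$ be a subgroup of $\hat W$ which contains all $x_jw_jx_j^{-1}$ and fixes a nontrivial character of $T$. Then some $W'$-invariant character $\chi$ of $T$ satisfies $\chi(\prod_jx_j(t_j))\ne\pm1$.*

The generic $\mathbf t$ form a dense open subset of $T^k$.

**1.5.** A semisimple element $\zeta$ of a Borel subgroup $xBx^{-1}$ (with $x\in G^0$) has a *value* $s\in T$ there, defined by $x^{-1}\zeta x\in sU$. It fixes a point of $Y(t)$ if and only if it commutes with $h$, lies in all $B_l$, and has its value at $B_0$ in $S$.

For $\mathbf s=(s_j)\in\prod_jS_j$ let $X_{\mathbf s}$ be the variety of pairs $(x,\zeta)$ such that $\zeta\in G^0$ is semisimple, fixes $x\in X$, and has value $s_j$ at the initial Borel subgroup of the $j$-th puncture. We set $\mathcal M_{\mathbf s}=[X_{\mathbf s}/G^0]$ and
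$$d(\mathbf s)=(2g-2+k)\dim Z_{G^0}(s_1)+\sum_j\big(m_j(s_j)-\dim S_j\big),\qquad d=d(1,\dots,1).$$
Over $\mathbf C$ we define
$$E_{st}(\mathcal M)=\sum_{\mathbf s}q^{(d-d(\mathbf s))/2}\,E(X_{\mathbf s})/E(G^0).$$

The next result shows that this is the usual stringy (orbifold) $E$-polynomial. Consider the following conditions.

(i) All punctures are tame.

(ii) For some puncture, some power of $\sigma_{i_1}\cdots\sigma_{i_m}c$, taken in the braid monoid extended by $\Gamma$, is left divisible by the longest element of $W$.

**Proposition 1.6.** *Let $\mathbf t\in T(\mathbf C)^k$ be generic and assume (i) or (ii). Then $\mathcal M$ is a smooth Deligne–Mumford stack of pure dimension $d$ (or is empty). Its inertia stack is $\bigsqcup_{\mathbf s}\mathcal M_{\mathbf s}$, and the age on $\mathcal M_{\mathbf s}$ is $(d-d(\mathbf s))/2$.*

Our main result does not require (i) or (ii).

**Theorem 1.7.** *Let $\mathbf t\in T(\mathbf C)^k$ and $\mathbf t^*\in T^*(\mathbf C)^k$ be generic. Then only finitely many $X_{\mathbf s}$ are nonempty, and*
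$$E_{st}(\mathcal M)=E_{st}(\mathcal M^*).$$

Both statements are proved in §4.

## 2. A doubled Hecke algebra

**2.1.** In this section we fix a finite field $F_q$ and a square root of $q$ in $\mathbf C$. We write $G_q,T_q,N_q,\dots$ for groups of $F_q$-points. For $s\in T_q$ let $U_s$ be the centralizer of $s$ in $U_q$; it has order $q^{(\dim Z_{G^0}(s)-r)/2}$. For $n\in N_q$ let $l_s(n)$ be the number of roots $\alpha>0$ with $\alpha(s)=1$ and $n^{-1}\alpha<0$.

(a) *Let $s,s'\in T_q$. The set $\{x\in G_q;\ x^{-1}sx=s'\}$ is the disjoint union of the sets $U_snU_{s'}$, where $n\in N_q$ and $n^{-1}sn=s'$. Such a set has $q^{l_s(n)}|U_s|$ elements.*

Indeed, write $x=unu'$ with $u\in U\cap nU^-n^{-1}$ and $u'\in U$, where $U^-$ is opposite to $U$. Now apply the uniqueness of this expression to the equation $x=sxs'^{-1}$.

Let $\mathcal C$ be the $\mathbf C$-algebra with basis $\{s,x\}$, where $s\in T_q$, $x\in G_q$ and $x^{-1}sx\in T_q$. The product $\{s,x\}\{s',x'\}$ is $\{s,xx'\}$ if $s'=x^{-1}sx$, and is $0$ otherwise. We set
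$$e_s=|U_s|^{-1}\sum_{u\in U_s}\{s,u\},\qquad \mathcal T_n=\sum_{s\in T_q}q^{l_s(n)/2}\,e_s\{s,n\}e_{n^{-1}sn}\quad(n\in N_q).$$
Let $\mathcal A=\sum_{s,s'}e_s\mathcal Ce_{s'}$. This is an algebra with unit $1=\mathcal T_1$. By (a), the elements $e_s\mathcal T_n$ form a basis of it.

**2.2.** We fix a symmetric perfect pairing $\psi:F_q^*\times F_q^*\to\mathbf C^*$. It induces a $\hat W$-invariant perfect pairing $\langle\,,\rangle:T_q\times T_q^*\to\mathbf C^*$. For $\lambda=(s,\kappa)\in T_q\times T_q^*$ we set
$$1_\lambda=|T_q|^{-1}\sum_{t\in T_q}\langle t,\kappa\rangle^{-1}e_s\mathcal T_t .$$
These are orthogonal idempotents with sum $1$. We have $\mathcal T_n1_\lambda=1_{n\lambda}\mathcal T_n$, and $\mathcal T_t1_\lambda=\langle t,\kappa\rangle1_\lambda$ for $t\in T_q$. The elements $1_\lambda\mathcal T_{\dot w}$ form a basis of $\mathcal A$. We define a linear form $\operatorname{tr}$ on $\mathcal A$ by $\operatorname{tr}(1_\lambda\mathcal T_{\dot w})=\delta_{w,1}$.

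For a reflection $\rho\in W$ with root $\alpha$, let $\pi_\rho$ be the sum of the $1_{(s,\kappa)}$ such that $\alpha(s)=1$ and $\check\alpha(\kappa)=1$. We show:

(a) $\mathcal T_n\mathcal T_{n'}=\mathcal T_{nn'}$ *if* $|nn'|=|n|+|n'|$;

(b) $\mathcal T_n\mathcal T_{n^{-1}}=1+z\,\pi_{\sigma_i}\mathcal T_n$ *if* $n=\dot\sigma_i^{\pm1}$.

Fix $s$ and put $s'=n^{-1}sn$. In (a), each root $\alpha>0$ satisfies $n\alpha>0$ or $n'^{-1}\alpha>0$. Hence $U_{s'}$ is the product of a subgroup which $n$ conjugates into $U$ and a subgroup which $n'^{-1}$ conjugates into $U$. So the middle idempotent $e_{s'}$ in $e_s\mathcal T_n\mathcal T_{n'}$ can be dropped. Since $l_s(nn')=l_s(n)+l_{s'}(n')$, (a) follows.

In (b), if $\alpha_i(s)\ne1$, then $nU_{s'}n^{-1}=U_s$ and $e_s\mathcal T_n\mathcal T_{n^{-1}}=e_s$. If $\alpha_i(s)=1$, then $s'=s$ and
$$e_s\mathcal T_n\mathcal T_{n^{-1}}=\sum_ue_s\{s,nun^{-1}\}e_s=e_s+q^{-1/2}\sum_{y\in F_q^*}e_s\mathcal T_{\check\alpha_i(y)}\mathcal T_n,$$
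where $u$ runs through the root subgroup of $\alpha_i$. The second equality is the Bruhat decomposition in $SL_2$. This proves (b).

**2.3.** Let $u_1,\dots,u_L$ be a word whose letters are simple reflections or elements of $\Gamma$. A *walk* for this word is a sequence $v_0,\dots,v_L$ in $\hat W$ with $v_0=v_L=1$ such that, for each $l$, one of the following holds:

- $v_l=v_{l-1}u_l$;
- $v_l=v_{l-1}$ and $|v_{l-1}u_l|<|v_{l-1}|$.

In the second case we call $l$ a *stay*, and we attach to it the reflection $v_{l-1}u_lv_{l-1}^{-1}$. Let $|p|$ be the number of stays of a walk $p$.

Choose $n_l\in\{\dot u_l,\dot u_l^{-1}\}$ lying over $u_l$. Let $\epsilon_p$ be the ordered product of the $n_l$ for which $l$ is not a stay. Then $\epsilon_p\in T(\mathbf Z)$, so $\epsilon_p^2=1$.

**Proposition 2.4.** *For $\lambda=(s,\kappa)$ we have*
$$\operatorname{tr}(1_\lambda\mathcal T_{n_1}\cdots\mathcal T_{n_L})=\sum_pz^{|p|}\langle\epsilon_p,\kappa\rangle,$$
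*where $p$ runs through the walks such that $\alpha(s)=\check\alpha(\kappa)=1$ for the root $\alpha$ of every stay.*

Let $n\in N_q$ lie over $v$. If $|vu_l|\ge|v|$, then $\mathcal T_n\mathcal T_{n_l}=\mathcal T_{nn_l}$. Otherwise $\mathcal T_n=\mathcal T_{nn_l}\mathcal T_{n_l^{-1}}$, and 2.2(b) gives
$$\mathcal T_n\mathcal T_{n_l}=\mathcal T_{nn_l}+z\,\pi_{vu_lv^{-1}}\mathcal T_n .$$
The proposition follows by multiplying out from left to right.

**2.5.** The signs can be removed from the relations in 2.2; this is needed only in 5.2. Choose a function $\gamma:F_q^*\to\mathbf C^*$ with $\gamma(1)=1$ and $\gamma(y)\gamma(y^{-1})=\psi(-1,y)$. For $w\in\hat W$ define $\mathcal T'_w$ by
$$\mathcal T'_w1_{(s,\kappa)}=\prod_{\alpha>0,\ w\alpha<0}\gamma(\check\alpha(\kappa))^{-1}\ \mathcal T_{\dot w}1_{(s,\kappa)}.$$
Then $\mathcal T'_w\mathcal T'_{w'}=\mathcal T'_{ww'}$ when the lengths add. Since $\dot\sigma_i^2=\check\alpha_i(-1)$, we have $(\mathcal T'_{\sigma_i})^2=1+z\pi_{\sigma_i}\mathcal T'_{\sigma_i}$. Hence:

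(a) *Proposition 2.4 holds for $\mathcal T'_{u_1}\cdots\mathcal T'_{u_L}$, without the factors $\langle\epsilon_p,\kappa\rangle$.*

These relations are unchanged when $s$ and $\kappa$ are interchanged. In particular the algebras $\mathcal A$ attached to $G$ and to $G^*$ are isomorphic.

## 3. Examples

**3.1.** Assume that $m=0$ and $c=1$. Then $Y(t)=G^0\times^BtU$. If $Z_{G^0}(t)=T$, this is the conjugacy class of $t$. If $t=1$, it is Springer's resolution. So when $\Gamma=1$ and all punctures are tame, $\mathcal M$ is the usual parabolic character stack. Theorem 1.7 then compares, for example, $Sp_{2n}$ with $SO_{2n+1}$, $Spin_{2n+1}$ with $PSp_{2n}$, and the simply connected with the adjoint group of type $D_n$, $E_6$ or $E_7$.

**3.2.** If $m=0$ and $c\ne1$, then $h$ lies in the component $D=G^0c$. For $S=T^c$, the varieties $Y(t)$ form a partition of the variety $\tilde D$ of [L21, 1.2].

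For $m>0$ the gallery records Stokes data at an irregular singularity whose formal monodromy normalizes a maximal torus; compare [BY15], [KW26].

Assume that $y=\sigma_{i_1}\cdots\sigma_{i_m}$ is a reduced expression, that $T^w$ is finite and that $S=T^w$. Then $Y(t)$ consists of the pairs $(h,B')$, with $h\in D$, such that $B',hB'h^{-1}$ are in relative position $y$. These are the varieties which underlie Lusztig's second description of Strata, see [L15, §5].

**3.3.** We check the theorem directly for $G=SL_2$, with $g=k=1$ and a tame puncture. The coarse space of $\mathcal M$ is the cubic surface
$$y_1^2+y_2^2+y_3^2-y_1y_2y_3-2=\operatorname{trace}(t),$$
whose $E$-polynomial is $q^2+4q+1$. Every stabilizer is $\{\pm1\}$, so $E_{st}(\mathcal M)=2(q^2+4q+1)$.

The stack $\mathcal M^*$ has two components. Each is the quotient of such a surface by the group of even sign changes, and has $E$-polynomial $q^2+q+1$. Each has three isolated points with stabilizer of order $2$ and age $1$. Thus $E_{st}(\mathcal M^*)=2(q^2+q+1+3q)$, as predicted.

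## 4. Proof of Theorem 1.7

**4.1.** In 4.1–4.3 we work over $F_q$. We fix $\mathbf t\in T_q^k$, not necessarily generic, and $\mathbf s\in\prod_jS_j(F_q)$. We write $s=s_1$ and compute
$$\#\mathcal M_{\mathbf s}=|X_{\mathbf s}(F_q)|/|G_q^0| .$$
We may assume that all $s_j$ lie in $Ws$, since otherwise both sides of 4.3(b) below are zero.

Let $\phi_j\in\mathcal C$ be the sum of the elements $\{s_j,h\}$ over the rational points of $Y_j(t_j)$ which are fixed by $s_j$ and have $B_0=B$. Let $\mathcal T^{(j)}=\mathcal T_{\dot\sigma_{i_1}}\cdots\mathcal T_{\dot\sigma_{i_m}}\mathcal T_c$ be formed from the $j$-th puncture. We show:

(a) $\displaystyle\phi_j=|U_s|\,q^{m_j(s_j)/2}(q-1)^{r-\dim S_j}\sum_{\kappa\in S_j^*(F_q)}\langle t_j,\kappa\rangle\,1_{(s_j,\kappa)}\mathcal T^{(j)}.$

A point with $B_0=B$ has a unique representative in which $x_0=1$ and $x_l=x_{l-1}u_l\dot\sigma_{i_l}$, with $u_l$ in the root subgroup of $\alpha_{i_l}$. The element $\tau\in T'_j(F_q)$ is arbitrary, and $h=x_mt'cu$ with $u\in U_q$ and with $t'\in T_q$ determined by $\tau$. The point is fixed by $s_j$ exactly when each $u_l$ commutes with $x_{l-1}^{-1}s_jx_{l-1}\in T_q$ and $u\in U_{s_j}$. Summing over $u,u_m,\dots,u_1$ in turn, we get
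$$\phi_j=|U_s|\,q^{m_j(s_j)/2}\sum_\tau e_{s_j}\mathcal T_{b(\tau)t_j}\mathcal T^{(j)}.$$
Now $\sum_\tau\langle b(\tau),\kappa\rangle$ equals $|T'_j(F_q)|$ if $\kappa\in S_j^*$, and is $0$ otherwise. This proves (a).

Let $f_j$ be the sum of the elements $\{s,h\}$ over the rational points of $Y_j(t_j)$ which are fixed by $s$, with value $s_j$ at $B_0$. It commutes with $e_s$. The possible $B_0$ are the conjugates of $B$ by the elements $u\dot x$, where $x\in W$, $x(s_j)=s$ and $u\in U_s$. There are $q^{l_s(\dot x)}$ of them for each $x$. Hence

(b) $\displaystyle e_sf_j=\sum_{x\in W}e_s\mathcal T_{\dot x}\,\phi_j\,\mathcal T_{\dot x^{-1}}.$

**4.2.** Let $f'_i=\sum\{s,[A,A']\}$, the sum being over the $A\in G_q^0c'_i$ and $A'\in G_q^0c''_i$ which commute with $s$. It commutes with $e_s$. For $\lambda=(s,\kappa)$ we show:

(a) $\displaystyle1_\lambda f'_i=|U_s|^2|T_q|^2\sum_{y,y'}1_\lambda\mathcal T_{\dot y}\mathcal T_{\dot y'}\mathcal T_{\dot y^{-1}}\mathcal T_{\dot y'^{-1}},$

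*where $y\in Wc'_i$ and $y'\in Wc''_i$ run through the elements which fix $\lambda$.*

For $u_1,u_2,u_3\in U_s$ we have
$$Au_1A'u_2A^{-1}u_3A'^{-1}=u_3\,[u_3^{-1}Au_2^{-1},\,u_2u_1A']\,u_2u_1 .$$
So in the sum $e_sf'_ie_s$ we may insert $e_s$ between any two consecutive letters of the commutator. By 2.1(a) we obtain
$$e_sf'_i=|U_s|^2\sum_{n,n'}e_s\mathcal T_n\mathcal T_{n'}\mathcal T_{n^{-1}}\mathcal T_{n'^{-1}},$$
where $n,n'\in N_q$ commute with $s$ and lie in the components given by $c'_i,c''_i$.

Write $n=t\dot y$ and $n'=t'\dot y'$, multiply on the left by $1_\lambda$, and sum over $t,t'\in T_q$. This gives the factor $|T_q|^2$ if
$$\kappa=yy'^{-1}y^{-1}\kappa\quad\text{and}\quad y^{-1}\kappa=y'yy'^{-1}y^{-1}\kappa,$$
and gives $0$ otherwise. The two conditions say that $y'$ fixes $y^{-1}\kappa$ and that $y^{-1}\kappa=y'\kappa$. They are therefore equivalent to $y\kappa=y'\kappa=\kappa$. This proves (a).

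**4.3.** The group $G_q^0$ acts transitively on the rational pairs consisting of a Borel subgroup and a semisimple element of it with value $s$. The stabilizer of $(B,s)$ is $T_qU_s$. Hence $|T_q||U_s|\,\#\mathcal M_{\mathbf s}$ is the coefficient of $\{s,1\}$ in $\phi_1f_2\cdots f_kf'_1\cdots f'_g$. On $e_s\mathcal Ae_s$ this coefficient is $|T_q|^{-1}|U_s|^{-1}\operatorname{tr}$. Thus

(a) $\#\mathcal M_{\mathbf s}=|T_q|^{-2}|U_s|^{-2}\operatorname{tr}(\phi_1f_2\cdots f_kf'_1\cdots f'_g).$

To expand this we introduce a finite set $\mathcal P$. We fix a reduced expression for each element of $\hat W$. For the inverse of an element we use the reversed expression, with inverted representatives. An element $p\in\mathcal P$ consists of elements $x_j\in W$ with $x_1=1$, elements $y_i\in Wc'_i$ and $y'_i\in Wc''_i$, and a walk for the word
$$\prod_j\big(x_j\,\sigma_{i_1}\cdots\sigma_{i_{m_j}}c_j\,x_j^{-1}\big)\ \prod_i\big(y_iy'_iy_i^{-1}y_i'^{-1}\big).$$
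We define diagonalizable groups
$$K_p=\{s\in T;\ x_j^{-1}s\in S_j,\ \ y_is=y'_is=s,\ \ \alpha(s)=1\},$$
$$K^*_p=\{\kappa\in T^*;\ x_j^{-1}\kappa\in S^*_j,\ \ y_i\kappa=y'_i\kappa=\kappa,\ \ \check\alpha(\kappa)=1\}.$$
The conditions are imposed for all $j$, all $i$, and the roots $\alpha$ of all stays. We write $p\sim\mathbf s$ if $s_1\in K_p$ and $x_j^{-1}s_1=s_j$ for all $j$. Finally we set
$$d_0=(2g-2+k)r-\sum_j\dim S_j,\qquad t_p=\prod_jx_j(t_j).$$

We substitute 4.1(a), 4.1(b) and 4.2(a) into (a). Each factor in (a) commutes with every $1_{(s,\kappa)}$, since $w_j$ fixes $S_j$ and $S_j^*$ pointwise. The scalar factors multiply to
$$|U_s|^{2g-2+k}\,q^{\sum_jm_j(s_j)/2}\,(q-1)^{d_0}=q^{d(\mathbf s)/2}z^{d_0}.$$
Using Proposition 2.4 we obtain

(b) $\displaystyle\#\mathcal M_{\mathbf s}=q^{d(\mathbf s)/2}\sum_{p\sim\mathbf s}z^{d_0+|p|}\sum_{\kappa\in K_p^*(F_q)}\langle\epsilon_pt_p,\kappa\rangle.$

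**4.4.** Let $W_p\subset\hat W$ be generated by the elements $x_jw_jx_j^{-1}$, $y_i$, $y'_i$ and the reflections of the stays. Both $K_p$ and $K_p^*$ have dimension equal to the rank of the lattice of $W_p$-invariant characters of $T$. We say that $p$ is *elliptic* if this rank is $0$, and we denote by $\mathcal P_{el}$ the set of elliptic $p$. Let $M$ be a common multiple of the orders $|K_p|,|K_p^*|$ (taken over $\mathbf C$) for $p\in\mathcal P_{el}$.

(a) *If $\mathbf t$ is generic and $p$ is not elliptic, then the inner sum in 4.3(b) is $0$.*

Indeed, take $\chi$ as in 1.4(a) for $W'=W_p$. Viewed as a cocharacter of $T^*$, it takes values in $K_p^*$. Since $\chi(\epsilon_p)=\pm1$, we have $\chi(\epsilon_pt_p)\ne1$. So $\kappa\mapsto\langle\epsilon_pt_p,\kappa\rangle$ is a nontrivial character of $K_p^*(F_q)$, and (a) follows.

(b) *Assume that $q\equiv1\bmod2M$ and that each $t_j$ is an $M$-th power in $T_q$. If $p$ is elliptic, then the inner sum in 4.3(b) is $|K_p^*|$.*

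Indeed, all points of $K_p^*$ are rational and have order dividing $M$, while $\epsilon_pt_p$ is an $M$-th power in $T_q$.

**4.5.** We now prove the theorem. Let $\mathbf t\in T(\mathbf C)^k$ be generic and let $\mathbf s\in\prod_jS_j(\mathbf C)$. We choose a finitely generated subring $R\subset\mathbf C$ with the following properties.

- It contains $1/(2M)$ and the $2M$-th roots of $1$.
- The $s_j$ and some $M$-th roots of the $t_j$ lie in $T(R)$.
- The finitely many numbers $\chi(t_p)^2-1$ needed in 4.4(a) are units of $R$.
- Each relation $s_1\in K_p$, $x^{-1}s_1=s_j$ or $\alpha(s_j)=1$ which fails over $\mathbf C$ also fails at every closed point of $\operatorname{Spec}R$.
- The variety $X_{\mathbf s}$ has a model over $R$ whose closed fibres are the corresponding varieties over finite fields.

By 4.3(b) and 4.4, for any homomorphism $R\to F_q$ we have
$$|X_{\mathbf s}(F_q)|=|G_q^0|\;q^{d(\mathbf s)/2}\sum_{p\in\mathcal P_{el},\ p\sim\mathbf s}z^{d_0+|p|}\,|K_p^*| .$$
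This holds for both square roots of $q$, and all terms are positive for the positive root. So only integer powers of $q$ occur. The right hand side is then a rational function of $q$ with integer values at infinitely many integers, hence a polynomial.

By Katz's theorem [HR08, Appendix], if a model of a complex variety has $P(q)$ points for every homomorphism $R\to F_q$, with $P$ a polynomial, then the variety has $E$-polynomial $P$. So the displayed expression is $E(X_{\mathbf s})$.

In particular $X_{\mathbf s}$ is empty unless $p\sim\mathbf s$ for some elliptic $p$. For each such $p$ there are exactly $|K_p|$ elements $\mathbf s$ with $p\sim\mathbf s$. This proves the finiteness assertion and gives

(a) $\displaystyle E_{st}(\mathcal M)=q^{d/2}\sum_{p\in\mathcal P_{el}}z^{d_0+|p|}\,|K_p|\,|K_p^*|.$

When we pass to $G^*$ and the dual punctures, the set $\mathcal P_{el}$ and the numbers $d,d_0,|p|$ do not change, while $K_p$ and $K_p^*$ are interchanged. Hence (a) is also the value of $E_{st}(\mathcal M^*)$. This proves Theorem 1.7.

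**4.6.** We prove Proposition 1.6. Let $x\in X(\mathbf C)$. Let $H$ be the group of elements of $G^0$ which commute with all $h_j,A_i,A'_i$ and lie in all the Borel subgroups of all the galleries. The stabilizer of $x$ has finite index in $H$. We show:

(a) *$H$ is finite.*

No point of $X$ is fixed by a nontrivial torus, since only finitely many $X_{\mathbf s}$ are nonempty. So if $H$ is infinite, its Lie algebra contains a nilpotent element $\eta\ne0$.

Assume 1.5(i). Let $\mu$ be the cocharacter of an $\mathfrak{sl}_2$-triple containing $\eta$. The group $Z_G(\eta)$ is the product of the centralizer of the triple and a unipotent group contracted by $\mu$. Hence the conjugates of $h_j,A_i,A'_i$ by $\mu(y)$ have limits as $y\to0$. For a tame puncture the map $Y(t)\to G$ is proper. Thus $\mu(y)x$ has a limit in $X$. This limit is fixed by a nontrivial torus, a contradiction.

Assume 1.5(ii). Extend the gallery of the puncture in question periodically, using $h$. The Lie algebras of all its terms contain $\eta$. This property is preserved by braid moves, because every term of a minimal gallery contains the intersection of its two ends. So $\eta$ lies in two opposite Borel subalgebras, a contradiction. This proves (a).

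Next, let $\eta\in\mathfrak g=\operatorname{Lie}G^0$ be orthogonal, for the Killing form, to the image of the (right trivialized) differential at $x$ of the map $h_1\cdots h_k\prod_i[A_i,A'_i]$. We can vary a point of $Y(t)$ by conjugation. We can also replace $h,x_{l+1},\dots,x_m$ by $uh,ux_{l+1},\dots,ux_m$, with $u$ in the unipotent radical of $B_l$. Applying this for $j=1,\dots,k$ in turn, we see that $\eta$ is fixed by all $h_j$ and lies in all the Borel subalgebras.

Varying $A_i$ shows that $A'_i$ fixes $A_i^{-1}\eta$. Varying $A'_i$ shows that $A_i$ fixes $A_i'^{-1}A_i^{-1}\eta$. So $A_i,A'_i$ fix $\eta$, for $i=1,\dots,g$ in turn. By (a), $\eta=0$. Hence $\mathcal M$ is a smooth Deligne–Mumford stack of pure dimension $d$. All automorphisms have finite order and so are semisimple, which gives the description of the inertia stack.

Finally, let $(x,\zeta)\in X_{\mathbf s}$. As a virtual representation of $\zeta$, the tangent space of $\mathcal M$ at $x$ is $(2g-2+k)\mathfrak g$, plus one line with eigenvalue $\beta_l(s_j)$ for each $j,l$, minus a trivial representation of dimension $\sum_j\dim S_j$. So its fixed subspace has dimension $d(\mathbf s)$.

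The multiset $\{\beta_l(s_j)\}_l$ is stable under inversion. Indeed, follow the value $s'$ of $\zeta$ along the $j$-th gallery. At the $l$-th step, the multiset $\{\alpha(s')\}_{\alpha>0}$ loses $\beta_l(s_j)$ and gains its inverse. At the end $s'=c_j(s_j)$, which has the same multiset as $s_j$.

Thus the eigenvalues of $\zeta$ on the tangent space are stable under inversion, and the age is $(d-d(\mathbf s))/2$. This proves Proposition 1.6.

## 5. Further results

**5.1.** In this subsection we work over $F_q$ with $q\equiv1\bmod2M$. For $\mathbf s\in\prod_jS_j(F_q)$ and $\boldsymbol\kappa\in\prod_jS_j^*(F_q)$ we set
$$\mathcal E(\mathbf s,\boldsymbol\kappa)=\sum_{p\in\mathcal P_{el},\ p\sim\mathbf s,\ p\sim\boldsymbol\kappa}z^{d_0+|p|}.$$
Here $p\sim\boldsymbol\kappa$, and $d^*(\boldsymbol\kappa)$ below, are defined in terms of $G^*$. From 4.3(b) and 4.4(a), applied to $G$ and to $G^*$, we get:

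(a) *For all generic $\mathbf t\in T_q^k$ and $\mathbf t^*\in T_q^{*k}$ we have*
$$\#\mathcal M_{\mathbf s}=q^{d(\mathbf s)/2}\sum_{\boldsymbol\kappa}\mathcal E(\mathbf s,\boldsymbol\kappa)\prod_j\langle t_j,\kappa_j\rangle,$$
$$\#\mathcal M^*_{\boldsymbol\kappa}=q^{d^*(\boldsymbol\kappa)/2}\sum_{\mathbf s}\mathcal E(\mathbf s,\boldsymbol\kappa)\prod_j\langle s_j,t_j^*\rangle .$$

Take $\mathbf s=1$. The part of $\#\mathcal M$ which varies with $\mathbf t$ by the character $\boldsymbol\kappa$ is then, up to a power of $q$, the part of $\#\mathcal M^*_{\boldsymbol\kappa}$ which does not vary with $\mathbf t^*$. The stack $\mathcal M^*_{\boldsymbol\kappa}$ classifies local systems for the centralizer of $\kappa_1$ in $G^*$. So (a) is an analogue, for character varieties, of Ngô's geometric stabilization [N10].

**5.2.** Assume that all punctures are tame. We show:

(a) *For any prime power $q$, any $\mathbf t\in T_q^k$ and any $\mathbf t^*\in T_q^{*k}$ we have*
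$$\sum_{\mathbf s}q^{-d(\mathbf s)/2}\,\#\mathcal M_{\mathbf s}\prod_j\langle s_j,t_j^*\rangle=\sum_{\boldsymbol\kappa}q^{-d^*(\boldsymbol\kappa)/2}\,\#\mathcal M^*_{\boldsymbol\kappa}\prod_j\langle t_j,\kappa_j\rangle .$$

The elements $\mathcal T_{\dot x}1_\lambda$ and $1_\lambda\mathcal T_{\dot x^{-1}}$ are scalar multiples of $\mathcal T'_x1_\lambda$ and $1_\lambda\mathcal T'_{x^{-1}}$. The two scalars are inverse to each other, since each of the two pairs has a product of trace $1$. Also $\mathcal T_c=\mathcal T'_c$ for $c\in\Gamma$. So we may replace $\mathcal T$ by $\mathcal T'$ in 4.1(b) and 4.2(a).

By 2.5(a), the formula 4.3(b) then holds without $\epsilon_p$. Hence, with $t_p^*=\prod_jx_j(t_j^*)$, both sides of (a) are equal to
$$\sum_{p\in\mathcal P}z^{d_0+|p|}\sum_{(s,\kappa)\in K_p(F_q)\times K_p^*(F_q)}\langle t_p,\kappa\rangle\langle s,t_p^*\rangle .$$

Note that (a) covers unipotent monodromy, reducible local systems and bad characteristic. The eigenvalues of the monodromy on one side become phases on the other, as in the duality of parameters predicted in [GW08].

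**5.3.** Assume that $g=0$, that $\Gamma=1$ and that all punctures are tame. Then $W_p$ is generated by the reflections of the stays. We have $(s,\kappa)\in K_p\times K_p^*$ if and only if $W_p$ is contained in the 2-parabolic subgroup $W_{s,\kappa}$ of 0.1. So 4.5(a) becomes
$$E_{st}(\mathcal M)=q^{d/2}\sum_{(s,\kappa)\in T(\mathbf C)\times T^*(\mathbf C)}F(W_{s,\kappa}),\qquad F(W')=\sum_{p\in\mathcal P_{el},\ W_p\subset W'}z^{d_0+|p|}.$$
The function $F$ depends only on $k$ and on the Coxeter group $W$. It vanishes unless $W'$ has rank $r$. Thus only isolated pairs $(s,\kappa)$ contribute. These are the same pairs which produce the 2-special representations, and hence the Strata, in [L15, 1.1(d)].

**5.4.** At a tame puncture with $j\ge2$ and $c_j=1$ we may replace $B$ by a standard parabolic subgroup $P_J=L_JU_J$. We take $t_j$ in the connected centre of $L_J$ and set $Y_j=G^0\times^{P_J}t_jU_J$. The value $s_j$ is now defined up to $W_J$. In $d(\mathbf s)$, the contribution $\dim Z_{G^0}(s_1)-r$ of this puncture is replaced by twice the number of roots of $U_J$ which kill $s_j$.

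(a) *Theorem 1.7 remains true, with the same $J$ used for $G^*$.*

Indeed, the rational conjugates of $P_J$ which contain $s$ are those by the elements $u\dot x$, with $u\in U_s$ and $x$ minimal in $xW_J$. Such an $\dot x$ conjugates $U\cap L_J$ into $U$. Hence 4.1(b) is replaced by
$$e_sf_j=|U_J\cap U_{s_j}|\sum_xe_s\mathcal T_{\dot x}\mathcal T_{t_j}\mathcal T_{\dot x^{-1}},$$
the sum being over the minimal $x$ with $x^{-1}s\in W_Js_j$. The arguments of 4.3–4.5 now apply, with $x_j$ restricted to minimal coset representatives.

If $Z_{G^0}(t_j)=L_J$, then $Y_j$ is a semisimple conjugacy class in the Stratum indexed by $j_{W_J}^W(\operatorname{sgn})$. If $t_j=1$, it maps onto the closure of the unipotent class in that Stratum. So in (a) the monodromies on the two sides are prescribed by corresponding Strata.

**5.5.** We expect that 1.7 and 5.1 come from isomorphisms of cohomology groups which preserve the weight filtration, up to the usual shifts and twists. We have not proved this.
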